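\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\val}{{\rm val}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\WD}{{\rm WD}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\bF}{{\bf F}}
\newcommand{\pf}{\noindent{\sc Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}{\bf\large On the Schneider--Teitelbaum conjecture\\ for symplectic and odd orthogonal groups}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $F$ be a finite extension of $\Qp$, let $G$ be one of the split groups $\Sp_{2n}(F)$ and $\SO_{2n+1}(F)$, let $K$ be a hyperspecial subgroup and let $V$ be an irreducible algebraic representation of $G$. A conjecture of Schneider--Teitelbaum and Breuil--Schneider says that the completion of the universal module ${\rm ind}_K^GV$ has a non-zero specialization at every point of the completed spherical Hecke algebra. We prove this for all $F$ and all $V$, when $p$ exceeds a bound depending only on $n$. For these $p$ we also show that Emerton's inequalities are sufficient for the existence of an invariant norm on $\pi\otimes V$, where $\pi$ is any irreducible smooth principal series representation or, more generally, is irreducibly induced from a generic supercuspidal representation. The local input is a connectedness theorem for matrices of periods on the Fargues--Fontaine curve.
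\end{abstract}

{\it AMS 2020} Mathematics subject classification: 22E50, 11F80, 11F70

\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Qp$. Let $G$ be the group of $F$-points of a split connected reductive group, with split maximal torus $T$ and hyperspecial subgroup $K$. Let $V$ be an irreducible $\Qp$-rational representation of $G$ over $\Qb$.\\

{\bf (1) The results.}

(1a) {\it Specializations of the universal module.} The algebra ${\mathfrak H}={\rm End}_G({\rm ind}_K^GV)$ is isomorphic to the usual spherical Hecke algebra. Its characters therefore come from unramified characters $\chi$ of $T$, and we put
$$M_\chi(V)={\rm ind}_K^GV\otimes_{{\mathfrak H},\chi}\Qb.$$
If $M_\chi(V)$ carries a non-zero $G$-invariant seminorm, then the valuation $\nu(\chi)$ of $\chi$ lies in a polytope $\cC_V$ determined by the highest weight of $V$. Schneider and Teitelbaum \cite{st}, and Breuil and Schneider \cite[\S6]{bs}, conjectured the converse. In their language, the completion of ${\rm ind}_K^GV$ should have a non-zero specialization at each point of the Banach--Hecke algebra.

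For $\GL_2(\Qp)$ this goes back to Berger and Breuil \cite{bb}. Results for $\GL_2(F)$ are in \cite{vig}, \cite{ieso}, \cite{assaf}. For $\GL_n(F)$, patching produces invariant norms at the points of automorphic components of deformation rings \cite{six}, \cite{pyv}. For general $G$ with connected center, Grosse-Kl\"onne \cite{gk} obtained invariant norms by proving that the integral universal module is free. In arbitrary rank his theorem requires $F=\Qp$ and a highest weight in the bottom $p$-alcove, and he gives reasons to doubt freeness outside this range. We remove the conditions on the field and on the weight for two infinite series of groups.\\

{\bf Theorem 1.1} (= Theorem \ref{spherical}) {\it For every $n$ there is a number $p_0(n)$ with the following property. Let $p\ge p_0(n)$, let $F/\Qp$ be any finite extension, let $G=\Sp_{2n}(F)$ or $G=\SO_{2n+1}(F)$, and let $V$ be arbitrary. Then $M_\chi(V)$ carries a non-zero $G$-invariant seminorm if and only if $\nu(\chi)\in\cC_V$.}\\

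(1b) {\it Ramified representations.} Emerton \cite{eme} gave necessary conditions for the existence of an invariant norm on $\pi\otimes V$, for $\pi$ smooth. Hu \cite{hu} showed that for $\GL_n$ they amount to weak admissibility, and Sorensen \cite{sor} constructed invariant norms when $\pi$ is in the discrete series. Tamely ramified principal series are proposed as the next case in \cite[\S1, (5c)]{gk}. Our method does not depend on the ramification.

Let $\sigma$ be an irreducible supercuspidal representation of a Levi subgroup of $G$, with normalized induction $I(\sigma)$. We say that $\sigma$ {\it has no monodromy} if its Langlands parameter is trivial on ${\rm SL}_2$. This holds for all smooth characters of $T$, and for all generic $\sigma$ \cite[\S7]{ckpss}.\\

{\bf Theorem 1.2} (see Theorem \ref{main}) {\it Let $p$, $F$, $G$, $V$ be as in Theorem 1.1. Suppose that $\sigma$ has no monodromy and that $I(\sigma)$ is irreducible. Then $I(\sigma)\otimes V$ admits a $G$-invariant norm if and only if $\nu(\sigma)\in\cC_V$.}\\

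{\bf (2) The methods.}

(2a) {\it Passage to the limit.} In a finitely generated family of representations, the existence of a non-zero invariant seminorm is a closed condition for the $p$-adic topology. It is therefore enough to treat a dense set of parameters. As in \cite{sor} and \cite{six}, the norms at these parameters come from automorphic forms on groups which are compact at infinity.

(2b) {\it Period matrices.} To produce the automorphic forms we use the potential automorphy theorem of \cite{blggt}, whose hypothesis at $p$ is potential diagonalizability. The published criteria for this property concern ordinary representations and small weights; see \cite{blggt}, \cite{geekisin} and, most recently, \cite{bll}. We verify it in all regular weights for the representations that we need. Following \cite{ff}, we describe a crystalline representation by a matrix of functions on the Fargues--Fontaine curve. We then forget the Galois action and deform this matrix to the identity by Gaussian elimination. The coordinates used here, namely the zeros of the principal minors and a unit at each zero, are borrowed from the theory of Zastava spaces \cite{fm}. Colmez's theorem that $\Qb$ is dense in $B_{\rm dR}^+$ \cite{col} allows us to restore a Galois action along the deformation, at the cost of a finite extension of the base field.\\

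{\bf (3) The strategy.} Suppose that $\nu(\sigma)\in\cC_V$ and that $\sigma$ is in general position. A general self-dual Hodge filtration turns the parameter of $\sigma$ into an orthogonal or symplectic potentially crystalline representation $\rho$. By the lifting theorem of Fakhruddin, Khare and Patrikis \cite{fkp}, $\rho$ is a limit of local components of global Galois representations. These are potentially automorphic by (2b). Solvable descent brings us back to a place with completion $F$, and the multiplicity formula of Arthur and Ta\"{\i}bi moves the automorphic forms to a definite form of $G$. This gives invariant norms at twists of $\sigma$ which converge to $\sigma$, and (2a) applies.\\

{\bf (4) Outline.} Section 2 fixes notation and proves the statement in (2a). Section 3 introduces period matrices, and Section 4 shows that any two of a given type can be joined. Section 5 deduces potential diagonalizability. These three sections do not involve $G$. Sections 6 and 7 construct the local and the global Galois representations. The theorems are proved in Section 8.\\

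{\bf (5) Further remarks.}

(5a) We do not prove the conjecture for all split groups. Even orthogonal groups, spin weights and exceptional groups are not covered, and neither are the primes $p<p_0(n)$. The bound $p_0(n)$ comes only from the quoted theorems of \cite{fkp} and \cite{blggt}. We do not make it explicit. Sections 2 to 6 hold for every $p$.

(5b) We use the endoscopic classification as published in \cite{art} and \cite{tai}. Theorems 1.1 and 1.2 thus rest on the same foundations as those works, including the stabilization of the twisted trace formula.

\section{Invariant seminorms in families}

From now on $G$ is the split group $\Sp_{2n}(F)$ or $\SO_{2n+1}(F)$. Let $\varpi$ be a uniformizer of $F$ and $q$ the cardinality of the residue field. Normalize the valuation of $\Qb$ by $\val(q)=[F:\Qp]$, so that the conjugates of $\varpi$ have valuation $1$. We fix an isomorphism $\iota:\Qb\cong{\mathbb C}$ and use it to identify smooth representations over the two fields. All seminorms are ultrametric.

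Identify $X^*(T)$ with ${\mathbb Z}^n$, so that the Weyl group consists of the signed permutations. The half sum $\eta$ of the positive roots is $(n,\dots,1)$, respectively $(n-\frac12,\dots,\frac12)$. Write $V=\bigotimes_\tau V_{\lambda_\tau}$, where $\tau$ runs through the embeddings $F\to\Qb$ and $\lambda_\tau$ is the highest weight. Put
$$\kappa_\tau=\lambda_\tau+\eta,\qquad \kappa=(\kappa_1,\dots,\kappa_n)=\sum_\tau\kappa_\tau .$$
The polytope $\cC_V$ is the convex hull of the Weyl orbit of $\kappa$, that is,
\begin{equation}\label{poly}
\cC_V=\Big\{\nu\in{\mathbb R}^n\ \Big|\ \sum_{i\in J}|\nu_i|\le\kappa_1+\dots+\kappa_{|J|}\ \mbox{ for all }J\subset\{1,\dots,n\}\Big\}.
\end{equation}

A standard Levi subgroup has the form $\GL_{n_1}(F)\times\dots\times\GL_{n_k}(F)\times G_0$, with $G_0$ of the same type as $G$. Let $\sigma=\sigma_1\boxtimes\dots\boxtimes\sigma_k\boxtimes\sigma_0$ be an irreducible supercuspidal representation of it, and let $\omega_i$ be the central character of $\sigma_i$. The vector $\nu(\sigma)\in{\mathbb Q}^n$ has the entry $\val(\omega_i(\varpi))/n_i$ repeated $n_i$ times, for $1\le i\le k$, followed by zeros. For $z\in(\Qb^\times)^k$ we let $\sigma_z$ be obtained by twisting each $\sigma_i$, $i\ge1$, by $z_i^{\val\circ\det}$.

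\begin{lem}\label{necessary} (Emerton) If $I(\sigma)\otimes V$ has a $G$-invariant norm, then $\nu(\sigma)\in\cC_V$.
\end{lem}

\pf Choose a Weyl conjugate $\sigma'$ of $\sigma$, on a standard Levi subgroup with block sizes $n'_i$, such that $-\nu(\sigma')$ is dominant. Let $U$ be the unipotent radical of the corresponding standard parabolic subgroup and put $U_0=U\cap K$. By the geometric lemma, $\sigma'$ occurs in the normalized Jacquet module of $I(\sigma)$ along $U$.

Let $j=n'_1+\dots+n'_i$, let $\mu$ be the cocharacter $(1^j,0^{n-j})$ and let $a=\mu(\varpi)$. The operator $\sum_{u\in U_0/aU_0a^{-1}}ua$ on $I(\sigma)^{U_0}\otimes V^U$ does not increase the norm. By Jacquet's lemma it has an eigenvalue of valuation $\langle\nu(\sigma')+\kappa,\mu\rangle$. Hence
$$\sum_{l\le j}|\nu(\sigma')_l|\le\sum_{l\le j}\kappa_l .$$
As a function of $j$, the left side is linear between these values of $j$ and constant after the last one. The right side is concave and increasing. So the inequality holds for all $j$.\epf

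\begin{pro}\label{closed} Let $R$ be a commutative $\Qb$-algebra and let $M$ be a finitely generated $R[G]$-module. Let $z_j,z:R\to\Qb$ be algebra homomorphisms with $z_j(a)\to z(a)$ for all $a\in R$. If every $M\otimes_{R,z_j}\Qb$ carries a non-zero $G$-invariant seminorm, then so does $M\otimes_{R,z}\Qb$.
\end{pro}

\pf Pull the seminorms back to $G$-invariant seminorms $\|\cdot\|_j$ on $M$. They satisfy $\|av\|_j=|z_j(a)|\,\|v\|_j$ for $a\in R$. Let $v_1,\dots,v_s$ generate $M$, and rescale so that $\max_i\|v_i\|_j=1$. For $v=\sum_la_lg_lv_{i_l}$ we have $\|v\|_j\le\max_l|z_j(a_l)|$, which is bounded in $j$. Let $\|v\|$ be the limit of $\|v\|_j$ along a fixed non-principal ultrafilter. This is a $G$-invariant seminorm with $\max_i\|v_i\|=1$ and $\|av\|=|z(a)|\,\|v\|$. It therefore factors through $M\otimes_{R,z}\Qb$.\epf

We put
$$(N,H,m)=(2n+1,\SO_{2n+1},0)\ \mbox{ if }G=\Sp_{2n}(F),$$
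$$(N,H,m)=(2n,{\rm GSp}_{2n},1)\ \mbox{ if }G=\SO_{2n+1}(F).$$
Suppose that $\sigma$ has no monodromy. For $i\ge1$ let $\phi_i$ be the irreducible representation of the Weil group $W_F$ attached to $\sigma_i$. Let $\phi_0$ be the parameter of $\sigma_0$ \cite{art}, viewed in the standard representation of the dual group. It is a sum of pairwise distinct self-dual irreducible representations of $W_F$. Put
$$\phi(\sigma)=\phi_0\oplus\bigoplus_{i=1}^k(\phi_i\oplus\phi_i^\vee).$$
This representation has dimension $N$. It is orthogonal with trivial determinant if $m=0$, and symplectic if $m=1$.

The following three properties hold for all $z$ in a dense Zariski open subset of $(\Qb^\times)^k$:
\begin{itemize}
\item $I(\sigma_z)$ is irreducible;
\item $\phi(\sigma_z)$ is multiplicity free;
\item ${\rm Hom}_{W_F}(\phi(\sigma_z),\phi(\sigma_z)|\cdot|)=0$.
\end{itemize}
The first is the generic irreducibility theorem \cite[Ch.~VI]{ren}. For the third, note that two self-dual irreducible representations never differ by the twist $|\cdot|$.\\

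{\bf Definition:} We say that $\sigma$ is {\it in general position} if the three properties hold for all $z$ in a Zariski neighbourhood of $1$.

\section{Period matrices}

Let $E/\Qp$ be finite, and let $X$ be the Fargues--Fontaine curve attached to $E$ and to the tilt of ${\mathbb C}_p$. For a closed point $x$ let $B_x^+$ be the completed local ring, $\xi_x$ a uniformizer, $B_x$ the fraction field and $C_x$ the residue field. For a non-empty finite set $S$ of closed points put $\cO_S=H^0(X-S,\cO)$. For a divisor $\Delta$ write $H^0(\Delta)=H^0(X,\cO(\Delta))$, and let $\deg\Delta$ be the sum of the multiplicities. We use the following facts from \cite{ff}.
\begin{itemize}
\item[(C1)] $X$ is a connected regular noetherian scheme of dimension one with infinitely many closed points, and $H^0(X,\cO)=E$. A divisor is principal if and only if it has degree $0$. If $\deg\Delta\ge0$ then $H^1(X,\cO(\Delta))=0$.
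\item[(C2)] $C_x$ is a complete algebraically closed extension of $E$. It has the same value group and the same residue field as the algebraic closure of $E$ in it.
\item[(C3)] $H^0(\Delta)$ and $B_x^+/\xi_x^k$ are $E$-Banach spaces. Multiplication and the expansion maps at closed points are continuous.
\item[(C4)] There is a set $\Sigma$ of closed points, indexed by the embeddings $x:E\to\Qb$, with $\cO_\Sigma=B_e\otimes_{\Qp}E$ and $B_x^+=B_{\rm dR}^+$ for $x\in\Sigma$. Here $B_e=B_{\rm cris}^{\varphi=1}$, the expansion at $x$ is $b\otimes a\mapsto b\,x(a)$, and $B^+_{\rm dR}/t^k$ has its usual topology.
\end{itemize}

{\bf Definition:} A {\it test algebra} is the ring $A$ of functions on a geometrically connected $E$-affinoid subdomain of the disc $\{|\lambda|\le1\}$ which contains the points $\lambda=0$ and $\lambda=1$.\\

For a test algebra $A$, and also for $A=E$, put
$$B^+_{x,A}=\varprojlim_k\,(B_x^+/\xi_x^k)\widehat\otimes_EA,\qquad B_{x,A}=B^+_{x,A}[1/\xi_x],\qquad \cO_{S,A}=\varinjlim_\Delta H^0(\Delta)\widehat\otimes_EA,$$
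where $\Delta$ runs through the divisors supported on $S$. An element or a matrix is called {\it integral at $x$} if its entries lie in $B^+_{x,A}$. An element of $B^+_{x,A}$ is a unit if and only if its image in $C_x\widehat\otimes_EA$ is a unit.

The functor $\widehat\otimes_EA$ is exact on Banach spaces. By (C1) and (C3), for $\Delta=\sum_{x\in S}\Delta_xx$ of degree $\ge0$ we obtain an exact sequence
\begin{equation}\label{cousin}
0\longrightarrow H^0(\Delta)\widehat\otimes_EA\longrightarrow\cO_{S,A}\longrightarrow\bigoplus_{x\in S}B_{x,A}/\xi_x^{-\Delta_x}B^+_{x,A}\longrightarrow0 .
\end{equation}
In particular, an element of $\cO_{S,A}$ which is integral at all points of $S$ lies in $A$. If $\Sigma\subset S$, an element which is integral at all points of $S-\Sigma$ lies in $\cO_{\Sigma,A}$.

\begin{lem}\label{avoid} Suppose we are given finitely many closed points $x_j$ and polynomials $P_j\in C_{x_j}[\lambda]$ with $P_j(0)P_j(1)\ne0$. There is a test algebra $A$ such that each $P_j$ is a unit in $C_{x_j}\widehat\otimes_EA$.
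\end{lem}

\pf We must remove from the disc finitely many points $z\in C_{x_j}-\{0,1\}$. By (C2) there is $c\in C_{x_j}$, algebraic over $E$, with $|z-c|<\min(|z|,|z-1|)$. Let $Q\in E[\lambda]$ be its minimal polynomial. Every root $c'$ of $Q$ satisfies $|c'|=|z|$ and $|1-c'|=|1-z|$. Hence $|z-c'|\le\min(|c'|,|1-c'|)$, with strict inequality for $c'=c$. It follows that
$$|Q(z)|<\min(|Q(0)|,|Q(1)|).$$
Impose the condition $|Q(\lambda)|\ge\min(|Q(0)|,|Q(1)|)$ for each $z$. The resulting affinoid contains $0$ and $1$. Geometrically it is the complement of finitely many open discs in the closed unit disc, so it is geometrically connected.\epf

For each $x\in\Sigma$ fix a diagonal matrix $\vartheta_x={\rm diag}(\vartheta_{x,1},\dots,\vartheta_{x,N})\in\GL_N(B_x)$ whose entries have pairwise distinct orders. Let $\mu_{x,1}<\dots<\mu_{x,N}$ be these orders, arranged increasingly. Put $\vartheta_x=1$ for $x\notin\Sigma$, and put $\Delta_i=\sum_{x\in\Sigma}\ord_x(\vartheta_{x,i})\,x$. We number the coordinates so that
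\begin{equation}\label{order}
\deg\Delta_1\le\dots\le\deg\Delta_N .
\end{equation}

{\bf Definition:} The set of {\it period matrices} over $A$ is
$$\cS(A)=\{f\in\GL_N(\cO_{\Sigma,A})\ |\ \vartheta_xf\in\GL_N(B^+_{x,A})\,\vartheta_x\,\GL_N(B^+_{x,A})\mbox{ for all }x\in\Sigma\}.$$
Put $\cG(A)=\prod_{x\in\Sigma}\GL_N(B^+_{x,A})$. An element $g=(g_x)$ of $\cG(A)$ is {\it adapted} to $f\in\cS(A)$ if $\vartheta_xf\in g_x\vartheta_x\GL_N(B^+_{x,A})$ for all $x\in\Sigma$. It is {\it admissible} if it is adapted to some $f$.\\

For $f\in\cS(A)$, both $\det f$ and its inverse are integral everywhere, so $\det f\in A^\times$. For $g\in\cG(A)$ put
$${\mathbb V}(g)=\{v\in\cO_{\Sigma,A}^N\ |\ \vartheta_xv\in g_x\vartheta_x(B^+_{x,A})^N\mbox{ for all }x\in\Sigma\}.$$
If $g$ is adapted to $f$, this condition says that $f^{-1}v$ is integral everywhere. Thus
\begin{equation}\label{free}
{\mathbb V}(g)=fA^N .
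\end{equation}
Fix $k\ge1$ with $|\mu_{x,i}|\le k$ for all $x$ and $i$. We give $\cG(A)$ the topology pulled back from the Banach algebra $\prod_x{\rm Mat}_N(B^+_{x,A}/\xi_x^{2k})$. A tuple of integral matrices which is close to an element of $\cG(A)$ is again in $\cG(A)$.

\begin{lem}\label{open} The admissible elements form an open subset of $\cG(A)$.
\end{lem}

\pf Consider the Banach $A$-modules
$$\Lambda=\{v\in\cO_{\Sigma,A}^N\ |\ \xi_x^k\vartheta_xv\mbox{ is integral at }x\mbox{ for all }x\in\Sigma\},$$
$$\Omega=\bigoplus_{x\in\Sigma}\xi_x^{-k}(B^+_{x,A})^N\big/\vartheta_x(B^+_{x,A})^N .$$
For $g\in\cG(A)$ let $\Theta_g:\Lambda\to\Omega$ be the map $v\mapsto(g_x^{-1}\vartheta_xv)_x$. It is $A$-linear with kernel ${\mathbb V}(g)$, and it depends continuously on $g$ for the operator norm.

Let $g$ be adapted to $f$. We claim that $\Theta_g$ is surjective. Given $w_x\in\xi_x^{-k}(B^+_{x,A})^N$, the sequence (\ref{cousin}) for $\Delta=0$ provides $u\in\cO_{\Sigma,A}^N$ such that $u-f^{-1}\vartheta_x^{-1}g_xw_x$ is integral at $x$ for all $x\in\Sigma$. Then $fu$ lies in $\Lambda$ and maps to $(w_x)_x$. Since $\Omega$ is the completed scalar extension of an $E$-Banach space, $\Theta_g$ has a continuous $A$-linear section $s$.

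For $g'$ close to $g$ the endomorphism $\Theta_{g'}s$ of $\Omega$ is invertible. Apply
$${\rm id}-s(\Theta_{g'}s)^{-1}\Theta_{g'}$$
to the columns of $f$. This gives a matrix $f'$ with columns in ${\mathbb V}(g')$, which tends to $f$ as $g'$ tends to $g$. The matrices $h_x=\vartheta_x^{-1}g_x'^{-1}\vartheta_xf'$ are integral, so $\det f'\in A$. As $\det f'$ tends to $\det f$, it is a unit for $g'$ close enough to $g$. Then the $h_x$ are invertible, $f'$ lies in $\cS(A)$, and $g'$ is adapted to $f'$.\epf

\section{Connectedness of the set of period matrices}

Let $\sim$ be the equivalence relation on $\cS(E)$ generated by $f(0)\sim f(1)$, for all test algebras $A$ and all $f\in\cS(A)$. For $c\in\GL_N(E)$ we have $f\sim fc$: apply Lemma \ref{avoid} to the polynomial $\det(1-\lambda+\lambda c)$.

\begin{pro}\label{connected} Any two elements of $\cS(E)$ are equivalent.
\end{pro}

The proof needs three lemmas. Let $d_i$ denote the leading principal minor of size $i$, with $d_0=1$, and let $e_{i,j}$ denote the matrix units.\\

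{\bf Definition:} A matrix $f\in\cS(E)$ is {\it good} if
\begin{itemize}
\item[(a)] $\ord_x\,d_i(\vartheta_xf)=\mu_{x,1}+\dots+\mu_{x,i}$ for all $x\in\Sigma$ and all $i$, and
\item[(b)] at each closed point outside $\Sigma$ at most one of the functions $d_i(f)$ vanishes.
\end{itemize}
For good $f$ and $1\le i<N$, let $Z_i(f)$ be the divisor of zeros of $d_i(f)$ on $X-\Sigma$. By (a) and (C1), its degree does not depend on $f$.

\begin{lem}\label{generic} Every $f\in\cS(E)$ is equivalent to a good matrix.
\end{lem}

\pf {\it Step 1:} Let $g$ be adapted to $f$. If $g'\in\cG(E)$ is close to $g$, then $(1-\lambda)g+\lambda g'$ is admissible over $E\langle\lambda\rangle$ by Lemma \ref{open}. By (\ref{free}), a period matrix to which it is adapted specializes at $\lambda=0$ to an element of $f\,\GL_N(E)$. So we may move $g$ slightly without changing the class of $f$.

Now $\vartheta_x$ differs from $\xi_x^{\mu_x}={\rm diag}(\xi_x^{\mu_{x,i}})$ by invertible integral matrices on both sides. The non-vanishing of minors is a dense condition on $\GL_N(C_x)$. We may therefore assume that
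$$\vartheta_xf=g_x\,\xi_x^{\mu_x}h_x\qquad(x\in\Sigma)$$
with new matrices $g_x,h_x\in\GL_N(B_x^+)$ such that all $d_i(g_x)$ are units. Replacing $f$ by $fc$ for a general $c\in\GL_N(E)$, we may assume that all $d_i(h_x)$ are units as well. Since the $\mu_{x,i}$ increase strictly, the Cauchy--Binet formula gives (a). In particular no $d_i(f)$ is zero.

{\it Step 2:} Put $h_x=f$ for $x\notin\Sigma$. Let ${\mathcal B}$ and ${\mathcal B}^-$ be the upper and lower triangular subgroups of $\GL_N$. For every closed point $x$, let $w_x$ be the permutation such that the image $\bar h_x$ of $h_x$ in $\GL_N(C_x)$ lies in ${\mathcal B}^-w_x{\mathcal B}$. Then $d_i(\bar h_x)\ne0$ if and only if $w_x$ preserves $\{1,\dots,i\}$. So $w_x=1$ on $\Sigma$ and at almost all other points, and (b) holds if every $w_x$ has length at most $1$.

Suppose that $\ell(w_y)\ge2$, and choose a simple reflection $s_i$ with $\ell(w_ys_i)<\ell(w_y)$. Replace $f$ by $f(1+ae_{i+1,i})$ with $a\in E$. At each $x$ the new permutation lies in $\{w_x,w_xs_i\}$, and it is the shorter of the two for all but at most one value of $a$. Choose $a$ so that it is the shorter one on $\Sigma$ and at all points with $w_x\ne1$. Then (a) still holds, and $\sum_x\max(\ell(w_x)-1,0)$ has decreased. We conclude by induction.\epf

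Let $f$ be good, and let $S$ be the union of $\Sigma$ and the supports of the $Z_i=Z_i(f)$. The $d_i(f)$ are units in $\cO_S$. Hence $f=l\delta u$ with $l$ lower unipotent, $u$ upper unipotent and $\delta$ diagonal, all with entries in $\cO_S$. We call $\delta$ the {\it diagonal part} of $f$. Its entries are $\delta_i=d_i(f)/d_{i-1}(f)$.

We now describe all good matrices with diagonal part $\delta$. Let $b=(b_y)_{y\in S-\Sigma}$ be a family of units $b_y\in B^+_{y,A}$. For $y$ in the support of $Z_i$ put
$$l_y=1-\delta_{i+1}b_y^{-1}e_{i+1,i},\qquad u_y=1+b_y\delta_i^{-1}e_{i,i+1}.$$
The matrix $l_y\delta u_y$ agrees with $\delta$ except in the rows and columns $i$ and $i+1$, where it has the block
\begin{equation}\label{block}
\begin{pmatrix}\delta_i&b_y\\-\delta_i\delta_{i+1}b_y^{-1}&0\end{pmatrix}.
\end{equation}
At $y$ the function $\delta_i$ vanishes, whereas $\delta_i\delta_{i+1}$ and the $\delta_j$ with $j\ne i,i+1$ are units. So $l_y\delta u_y\in\GL_N(B^+_{y,A})$. For $x\in\Sigma$ put $l_x=u_x=1$.

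A {\it solution} for $b$ is a pair $(\tilde l,\tilde u)$ of a lower and an upper unipotent matrix over $\cO_{S,A}$ such that
\begin{equation}\label{solution}
\vartheta_x\,\tilde l\,l_x^{-1}\vartheta_x^{-1}\quad\mbox{and}\quad u_x^{-1}\tilde u\quad\mbox{ are integral at $x$, for all }x\in S .
\end{equation}

\begin{lem}\label{glue} (i) A solution exists for every $b$, and $\tilde l\delta\tilde u\in\cS(A)$ for every solution.

(ii) For $A=E$, the matrices $\tilde l\delta\tilde u$ obtained in this way are exactly the good matrices with diagonal part $\delta$.

(iii) Two good matrices with the same divisors $Z_1,\dots,Z_{N-1}$ are equivalent.
\end{lem}

\pf (i) We construct $\tilde l$ one subdiagonal at a time. Adding $c\,e_{i,j}$ to $\tilde l$, where $i>j$, changes the $(i,j)$-entry of $\vartheta_x\tilde l\,l_x^{-1}\vartheta_x^{-1}$ by $\vartheta_{x,i}\vartheta_{x,j}^{-1}c$. All other entries that change are further from the diagonal. By (\ref{order}) we have $\deg(\Delta_i-\Delta_j)\ge0$. So (\ref{cousin}) gives $c\in\cO_{S,A}$ making the $(i,j)$-entry integral at all $x\in S$. The matrix $\tilde u$ is constructed in the same way, using (\ref{cousin}) for $\Delta=0$.

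Put $\tilde f=\tilde l\delta\tilde u$. At $y\in S-\Sigma$ it is the product of the integral matrices $\tilde l\,l_y^{-1}$, $l_y\delta u_y$ and $u_y^{-1}\tilde u$. Its determinant is $\det f\in E^\times$. Hence $\tilde f\in\GL_N(\cO_{\Sigma,A})$. At $x\in\Sigma$ we have
$$\vartheta_x\tilde f=(\vartheta_x\tilde l\vartheta_x^{-1})(\vartheta_x\delta)\tilde u .$$
The outer factors are integral and unipotent. By (a), the entries of $\vartheta_x\delta$ have orders $\mu_{x,1},\dots,\mu_{x,N}$. Thus $\tilde f\in\cS(A)$.

(ii) The matrix $\tilde f$ has the same leading principal minors as $f$, so it is good. For the converse it suffices to show that $(l,u)$ is a solution for some $b$.

Let $x\in\Sigma$. The matrices $\vartheta_xl\vartheta_x^{-1}$ and $u$ are the unipotent factors in the Gauss decomposition of $\vartheta_xf$. Each of their entries is therefore the quotient of an $i\times i$ minor of $\vartheta_xf$ by $d_i(\vartheta_xf)$, for some $i$. Every such minor has order at least $\mu_{x,1}+\dots+\mu_{x,i}$. So the entries are integral by (a).

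Let $y$ lie in the support of $Z_i$. The $d_j(f)$ with $j\ne i$ are units at $y$. Multiplying $f$ on the left by lower and on the right by upper unipotent matrices over $B_y^+$, we can make it diagonal except for an invertible block in the rows and columns $i$ and $i+1$. The upper left entry $\delta_i$ of this block is not a unit, so its upper right entry $b_y$ is a unit. One more row operation brings the block into the form (\ref{block}). The uniqueness of the Gauss decomposition now gives (\ref{solution}) at $y$.

(iii) By (a) and (C1), the two diagonal parts differ by a diagonal element of $\GL_N(E)$. So we may assume that both are $\delta$. By (ii) the two matrices come from solutions for families $b$ and $b'$.

Suppose first that $b=b'$. The conditions (\ref{solution}) are affine linear in $\tilde l$ and $\tilde u$. Linear interpolation between the two solutions is therefore a solution over $E\langle\lambda\rangle$, and the two matrices are equivalent by (i).

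In general, Lemma \ref{avoid} gives a test algebra over which all $(1-\lambda)b_y+\lambda b'_y$ are units. By (i) there is a solution for this family. It specializes at $0$ and $1$ to solutions for $b$ and $b'$, and we conclude by the first case.\epf

\begin{lem}\label{move} Let $f$ be good and let $1\le i<N$. Let $Z'$ be an effective divisor of the same degree as $Z_i(f)$ whose support is disjoint from $S$. Then there is a good $f'\sim f$ with $Z_i(f')=Z'$ and $Z_j(f')=Z_j(f)$ for $j\ne i$.
\end{lem}

\pf By (C1) there is a rational function $h$ with divisor $Z'-Z_i$. Put $b_y=h\delta_i$ for $y$ in the support of $Z_i$; this is a unit at $y$. Put $b_y=1$ for the other $y\in S-\Sigma$. Let $(\tilde l,\tilde u)$ be a solution for $b$. By Lemma \ref{glue}, $\tilde f=\tilde l\delta\tilde u$ is good and equivalent to $f$.

By (\ref{solution}), the function $\tilde u_{i,i+1}-h$ is integral everywhere, so it is a constant $a\in E$. The minor of $\tilde f$ with rows $1,\dots,i$ and columns $1,\dots,i-1,i+1$ is $d_i(f)\tilde u_{i,i+1}$. Let $f'\in\tilde f\,\GL_N(E)$ be obtained by replacing the columns $(\tilde f_i,\tilde f_{i+1})$ by $(\tilde f_{i+1}-a\tilde f_i,\tilde f_i)$. Then
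$$d_i(f')=h\,d_i(f),\qquad d_j(f')=\pm d_j(f)\quad(j\ne i).$$
Since $h$ is a unit at the points of $\Sigma$, the matrix $f'$ has the required properties.\epf

\noindent{\sc Proof of Proposition \ref{connected}:} By Lemma \ref{generic} we may assume that the two matrices are good. Their divisors $Z_i$ have the same degrees. Choose effective divisors $Z'_1,\dots,Z'_{N-1}$ of these degrees whose supports are pairwise disjoint, and disjoint from $\Sigma$ and from the divisors of both matrices. Applying Lemma \ref{move} for $i=1,\dots,N-1$, we replace each matrix by an equivalent good matrix with divisors $Z_i'$. Lemma \ref{glue} (iii) finishes the proof.\epf

\section{Potential diagonalizability}

For a field $L$ we write $\Gamma_L$ for its absolute Galois group. Let $L/\Qp$ be finite. We recall some notions from \cite[\S1.4]{blggt}. Two crystalline representations $\Gamma_L\to\GL_N(\overline{\mathbb Z}_p)$ are said to {\it connect} if, up to conjugation, they have the same reduction and lie on a common irreducible component of the geometric generic fibre of a crystalline lifting ring with fixed labelled Hodge--Tate weights. This is an equivalence relation, and it is preserved by restriction to open subgroups. A representation is {\it potentially diagonalizable} if its restriction to some open subgroup connects to a sum of crystalline characters. This property does not depend on the choice of a lattice \cite[Lemma 1.4.1]{blggt}.

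\begin{lem}\label{family} Let $A$ be a test algebra and let $\rho_A:\Gamma_L\to\GL_N(A)$ be continuous. Suppose that its specializations at all closed points are crystalline, with the same labelled Hodge--Tate weights. Then $\rho_A(0)$ is potentially diagonalizable if and only if $\rho_A(1)$ is.
\end{lem}

\pf Let $A^\circ$ be the ring of power bounded elements. After enlarging $L$ we have $\rho_A\equiv1$ modulo $pA^\circ$. So $\rho_A$ defines a homomorphism from the universal lifting ring of the trivial residual representation to $A^\circ$. As $A$ is reduced and Jacobson, this homomorphism factors through the crystalline quotient with the given weights. As $A\otimes_E\Qb$ is a domain, the two specializations connect.\epf

\begin{satz}\label{pd} Let $\rho:\Gamma_L\to\GL_N(E)$ be crystalline, with $N$ distinct Hodge--Tate weights at each embedding. Suppose that $D=D_{\rm cris}(\rho)$, as a $\varphi$-module with coefficients in $E$, is a direct sum of modules $D_1,\dots,D_N$ of rank one. Then $\rho$ is potentially diagonalizable.
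\end{satz}

\pf We are free to enlarge $E$ and $L$. We always take $L$ to contain the conjugates of $E$. Then $D_L=\prod_{x\in\Sigma}D_x$, where each $D_x$ is a filtered $L$-vector space of dimension $N$.

{\it Step 1: A split filtration on $D$.} Let $h_x\in{\mathbb Z}^N$ be the increasing list of jumps of $D_x$, and put $h=\sum_xh_x$. Let $a_i$ be $[E:\Qp]$ times the slope of $D_i$. A filtration on $D_i$ is weakly admissible exactly when its jumps add up to $a_i$.

Weak admissibility of $D$ shows that the sum of any $j$ of the $a_i$ is at least the sum of the first $j$ entries of $h$, with equality for $j=N$. Hence $(a_i)_i=\sum_wc_w\,w(h)$ is a convex combination of permutations of $h$, and the $c_w$ can be taken rational. Let $e$ be a common denominator, and replace $E$ by an extension of degree $e$. This multiplies each $a_i$ by $e$, and replaces each $x$ by $e$ embeddings with the same jumps. At $ec_w$ of these embeddings give $D_i$ the jump $w(h_x)_i$. Each $D_i$ becomes weakly admissible, so it comes from a crystalline character $\psi_i$.

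Thus $\psi=\bigoplus_i\psi_i$ has the same $\varphi$-module and the same labelled weights as $\rho$.

{\it Step 2: Galois representations from period matrices.} For $x\in\Sigma$ choose $\vartheta_{x,i}\in B_{\rm dR}^\times$ with $\gamma(\vartheta_{x,i})=x(\psi_i(\gamma))\vartheta_{x,i}$ for all $\gamma\in\Gamma_L$. For each $x$ the orders of these periods are distinct. We number the $\psi_i$ so that (\ref{order}) holds, and apply Sections 3 and 4 to the matrices $\vartheta_x$.

Identify $\psi\otimes_{\Qp}B_e$ with $\cO_\Sigma^N$. The resulting action of $\Gamma_L$ extends $A$-linearly to $\cO^N_{\Sigma,A}$. The map $v\mapsto\vartheta_xv$ transforms it into the natural action on $B_{x,A}^N$.

Call $g\in\cG(A)$ {\it algebraic} if there is a finite extension $L'/L$ such that each $g_x$ has entries in $L'\otimes_{x,E}A$. Since $\Qb$ is dense in $B^+_{\rm dR}/t^{2k}$ \cite{col}, the algebraic elements are dense in $\cG(A)$.

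Let $g$ be algebraic and adapted to $f$. Then ${\mathbb V}(g)=fA^N$ is stable under $\Gamma_{L'}$. The action is continuous, because ${\mathbb V}(g)$ is a closed submodule of the Banach module $\Lambda$ in the proof of Lemma \ref{open}. Let $\rho'$ be its specialization at a closed point with residue field $E'$. The specialization of $f$ is an equivariant isomorphism
$$\rho'\otimes_{\Qp}B_e\cong(\psi\otimes_EE')\otimes_{\Qp}B_e .$$
So $\rho'$ is crystalline. Its weights at $x$ are given by the relative position of the lattices $g_x\vartheta_x(B_x^+)^N$ and $(B_x^+)^N$, extended to $E'$. They are therefore the weights of $\psi$. In particular Lemma \ref{family} applies to ${\mathbb V}(g)$.

We have ${\mathbb V}(1)=\psi$. The representation $\rho$ also arises in this way. Indeed,
$$\rho\otimes_{\Qp}B_e=(D\otimes B_{\rm cris})^{\varphi=1}=\psi\otimes_{\Qp}B_e,$$
so a basis of $\rho$ gives a matrix $f\in\GL_N(\cO_\Sigma)$. The periods $\vartheta_{x,i}$ identify $D_x$ with $L^N$. The filtrations on $D_x$ coming from $\psi$ and from $\rho$ have the same type, so some $g_x\in\GL_N(L)$ carries the first to the second. Taking ${\rm Fil}^0(D_x\otimes_LB_{\rm dR})$ gives
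$$\vartheta_xf(B_x^+)^N=g_x\vartheta_x(B_x^+)^N .$$
Hence $f\in\cS(E)$, the algebraic element $g$ is adapted to it, and ${\mathbb V}(g)=\rho$.

{\it Step 3: A locally constant property.} Let $g\in\cG(E)$ be admissible. By Lemma \ref{open} for $E\langle\lambda\rangle$, there is a neighbourhood of $g$ such that $(1-\lambda)g'+\lambda g''$ is admissible for all $g',g''$ in it. By Step 2 and Lemma \ref{family}, the representation ${\mathbb V}(g')$ is potentially diagonalizable either for all algebraic $g'$ in this neighbourhood or for none. In the first case we say that $g$ {\it has property} (D).

Property (D) is locally constant on the admissible elements of $\cG(E)$. For algebraic $g$ it means that ${\mathbb V}(g)$ is potentially diagonalizable.

Let $A$ be a test algebra and let $g\in\cG(A)$ be admissible. Approximate $g$ by an algebraic element, which is admissible by Lemma \ref{open}. Lemma \ref{family} and local constancy show that
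\begin{equation}\label{propagate}
g(0)\mbox{ has (D)}\quad\Longleftrightarrow\quad g(1)\mbox{ has (D)}.
\end{equation}

{\it Step 4: Conclusion.} Let $g,g'\in\cG(E)$ be adapted to the same $f$. Then $g'_x=g_xc_x$, where $c_x$ and $\vartheta_x^{-1}c_x\vartheta_x$ both lie in $\GL_N(B_x^+)$. The matrix $1-\lambda+\lambda c_x$ and its conjugate by $\vartheta_x^{-1}$ are integral and have the same determinant. By Lemma \ref{avoid}, these determinants are units over a suitable test algebra. Over this algebra $(1-\lambda)g+\lambda g'$ is adapted to $f$. By (\ref{propagate}), $g$ has (D) if and only if $g'$ has (D).

So (D) is a property of $f\in\cS(E)$. By (\ref{propagate}) again, it depends only on the equivalence class of $f$. It holds for $f=1$. By Proposition \ref{connected} it holds for every $f$, and in particular for the period matrix of $\rho$.\epf

\section{Self-dual potentially crystalline representations}

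We return to the notation of Section 2 and use the conventions of \cite{blggt}. Uniformizers correspond to geometric Frobenius elements. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\WD(\epsilon)=|\cdot|$. For $\tau:F\to\Qb$ let ${\rm HT}_\tau$ consist of the integers $\frac m2\pm\kappa_{\tau,i}$ for $1\le i\le n$, together with $0$ if $N$ is odd. These $N$ integers are distinct.

\begin{pro}\label{local} Suppose that $\sigma$ has no monodromy, that it is in general position and that $\nu(\sigma)\in\cC_V$. Then there are a finite extension $E/\Qp$ and a potentially crystalline representation $\rho:\Gamma_F\to H(\cO_E)$ with multiplier $\epsilon^{-m}$, with Hodge--Tate weights ${\rm HT}_\tau$, and with $\WD(\rho)\cong\phi(\sigma)|\cdot|^{-m/2}$.
\end{pro}

\pf Choose a finite Galois extension $F'/F$ over which $\phi(\sigma)$ becomes unramified, and take $E$ large. Fontaine's functor is an equivalence of categories \cite[Prop.~4.1]{bs} and is compatible with tensor products. So $\phi(\sigma)|\cdot|^{-m/2}$ comes from a $(\varphi,{\rm Gal}(F'/F))$-module $D$ with coefficients in $E$. It carries a perfect pairing with values in the module $D(\epsilon^{-m})$ of $\epsilon^{-m}$, which is symmetric if $m=0$ and alternating if $m=1$.

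A Hodge filtration on $D$ amounts to a filtration on an $N$-dimensional $E$-vector space $D_\tau$ for each $\tau$. For a subobject $D'$ put
$$\deg D'=\sum_\tau(\mbox{sum of the jumps of }D'_\tau)-\val\big(\det\WD(D')({\rm Frob})\big).$$
Weak admissibility means that $\deg D=0$ and that $\deg D'\le0$ for all $D'$.

Since $\phi(\sigma)$ is multiplicity free, $D$ has only finitely many subobjects. An isotropic one corresponds to a sum of some of the $\phi_i$ and $\phi_i^\vee$ with $i\ge1$, at most one from each pair.

For each $\tau$ choose a complete self-dual flag in $D_\tau$ with the following property: for every isotropic subobject $D'$, of rank $j$ say, $D'_\tau$ meets the member of the flag of dimension $N-j$ trivially. For each $D'$ this is a non-empty open condition on the variety of self-dual flags. That variety is irreducible, so such a flag exists after enlarging $E$. Use it to define a filtration with jumps ${\rm HT}_\tau$. The pairing is then compatible with the filtrations, and $\deg D=0$. For $D'$ isotropic of rank $j$, the jumps of $D'_\tau$ are the $j$ smallest ones. Hence
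$$\deg D'=-(\kappa_1+\dots+\kappa_j)+\sum_{l\in J}\pm\nu(\sigma)_l$$
for a set $J$ with $j$ elements. By (\ref{poly}) this is $\le0$.

Suppose that $D$ is not weakly admissible. The first step $D'$ of its Harder--Narasimhan filtration is semistable of positive slope. The pairing gives a morphism from $D'$ to $D'^\vee\otimes D(\epsilon^{-m})$, which is semistable of negative slope. This morphism is zero, so $D'$ is isotropic. That contradicts the preceding inequality.

By \cite{cf}, $D$ comes from a potentially crystalline representation with a pairing into $\epsilon^{-m}$. If $m=0$ its determinant is trivial, because $\det\phi(\sigma)=1$ and the weights at each $\tau$ add up to $0$. After enlarging $E$, its compact image can be conjugated into $H(\cO_E)$.\epf

\section{Approximation by automorphic representations}

We use the following two theorems. In both, $\bF$ is a totally real number field. A representation $\bar r:\Gamma_\bF\to H(\overline{\mathbb F}_p)$ is {\it odd} if the fixed space of every complex conjugation on the Lie algebra of $H^{\rm der}$ has the dimension of the flag variety of $H$.\\

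{\bf (L)} \cite[Theorem A]{fkp} {\it Let $p$ be larger than a bound depending only on $H$. Let $\bar r:\Gamma_\bF\to H(\overline{\mathbb F}_p)$ be odd and unramified outside $p$, with multiplier $\bar\epsilon^{-m}$. Suppose that $[\bF(\zeta_p):\bF]=p-1$ and that $\bar r|_{\Gamma_{\bF(\zeta_p)}}$ is absolutely irreducible. For each $v|p$ let $\rho_v$ be a de Rham lift of $\bar r|_{\Gamma_{\bF_v}}$ with multiplier $\epsilon^{-m}$ and regular Hodge--Tate cocharacters. Then there is a finite extension $E/\Qp$ such that for every $j\ge1$ the representation $\bar r$ has a lift $r_j:\Gamma_\bF\to H(\cO_E)$ with the following properties. It is almost everywhere unramified, it has multiplier $\epsilon^{-m}$, and its image contains an open subgroup of $H^{\rm der}(\cO_E)$. At each $v|p$ it is de Rham with the same weights and inertial type as $\rho_v$, and it is congruent modulo $p^j$ to a conjugate of $\rho_v$.}\\

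{\bf (A)} \cite[Theorem C]{blggt} {\it Let $p\ge2(N+1)$. Let $r:\Gamma_\bF\to\GL_N(\Qb)$ be continuous and almost everywhere unramified. Suppose that $r$ is symplectic with totally odd multiplier or orthogonal with totally even multiplier, that it is potentially diagonalizable with distinct Hodge--Tate weights at all $v|p$, and that $\bar r|_{\Gamma_{\bF(\zeta_p)}}$ is irreducible. Then there is a finite totally real Galois extension $\bF'/\bF$ such that $r|_{\Gamma_{\bF'}}$ is attached to a regular algebraic, essentially self-dual, cuspidal automorphic representation of $\GL_N({\mathbb A}_{\bF'})$.}\\

We choose $p_0(n)$ so that both theorems apply to $H$ for all $p\ge p_0(n)$.

\begin{pro}\label{global} Let $p\ge p_0(n)$ and let $\sigma$ be as in Proposition \ref{local}. There is a sequence $z_j\to1$ in $(\Qb^\times)^k$ such that every $I(\sigma_{z_j})\otimes V$ carries a non-zero $G$-invariant seminorm.
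\end{pro}

\pf Let $\rho$ be given by Proposition \ref{local}, and let $k_E$ be the residue field of $E$.

{\it Step 1: The residual representation.} Choose a totally real field of even degree, linearly disjoint from ${\mathbb Q}(\zeta_p)$, all of whose completions above $p$ are isomorphic to $F$. To find one, approximate a polynomial defining the $\Qp$-algebra $F\times F$ by an irreducible rational polynomial which splits over ${\mathbb R}$ and at a prime inert in ${\mathbb Q}(\zeta_p)$.

By \cite[Prop.~3.2]{cal} there are a totally real extension $\bF$, in which the places above $p$ split completely, and a representation $\bar r:\Gamma_\bF\to H(k_E)$ such that
\begin{itemize}
\item $\bar r|_{\Gamma_{\bF_v}}$ is conjugate to $\bar\rho$ for all $v|p$,
\item $\bar r$ is odd, and
\item $(\bar r,\bar\epsilon):\Gamma_\bF\to H(k_E)\times{\mathbb F}_p^\times$ is surjective.
\end{itemize}
If $m=1$, the product of the multiplier of $\bar r$ with $\bar\epsilon$ is trivial at all places above $p$ and $\infty$. In this case replace $\bF$ by the field cut out by this character. In both cases $\bar r$ now has multiplier $\bar\epsilon^{-m}$, we have $[\bF(\zeta_p):\bF]=p-1$, and $\bar r(\Gamma_{\bF(\zeta_p)})=H^{\rm der}(k_E)$. The latter group is absolutely irreducible in $\GL_N$.

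By \cite[Lemma 4.1.2]{cht}, a further totally real solvable extension, split above $p$, makes $\bar r$ unramified outside $p$ and preserves these properties.

{\it Step 2: The lifts.} Apply (L), taking for each $\rho_v$ a conjugate of $\rho$. Let $v|p$. Suitable conjugates of the $r_j|_{\Gamma_{\bF_v}}$ converge to $\rho$ in the generic fibre of a potentially semistable lifting ring. Over this generic fibre there is a $(\varphi,N)$-module with descent data which interpolates Fontaine's functor \cite[\S\S2.5, 2.7]{kis}. So the traces of the semisimple $W_F$-representations
$$\phi^{(j)}=\WD(r_j|_{\Gamma_{\bF_v}})^{\rm ss}\,|\cdot|^{m/2}$$
converge to those of $\phi(\sigma)$.

All $\phi^{(j)}$ have the same restriction to inertia as $\phi(\sigma)$. Their irreducible constituents are therefore unramified twists of the constituents $\phi_\alpha$ of $\phi(\sigma)$. The twisting parameters stay in a compact subset of $\Qb^\times$, because the characteristic polynomials of a Frobenius element converge and have coefficients in a fixed finite extension of $\Qp$. Passing to a subsequence and comparing traces in the limit, we get
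$$\phi^{(j)}=\bigoplus_\alpha\phi_\alpha\otimes{\rm unr}(z_{j,\alpha}),\qquad z_{j,\alpha}\to1 .$$
Now $\phi^{(j)}$ is self-dual, the $\phi_\alpha$ are pairwise distinct, and each is fixed by only finitely many unramified twists. So for large $j$ the parameters of $\phi_\alpha$ and $\phi_\alpha^\vee$ are inverse to each other, and they equal $1$ when $\phi_\alpha$ is self-dual. Thus $\phi^{(j)}=\phi(\sigma_{z_j})$ with $z_j\to1$.

For large $j$, general position has two consequences. The monodromy operator of $r_j|_{\Gamma_{\bF_v}}$ vanishes. Moreover its Weil representation is multiplicity free, hence semisimple. Over a suitable finite extension, $r_j|_{\Gamma_{\bF_v}}$ is therefore crystalline and its $\varphi$-module is a sum of modules of rank one. By Theorem \ref{pd} it is potentially diagonalizable.

We pass to a subsequence for which all this holds at every $v|p$. From now on we fix one place $v|p$ and a large index $j$, and we write $r=r_j$ and $z=z_j$.

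{\it Step 3: Automorphy.} Apply (A) to $r$. Let $\bF''\subset\bF'$ be the fixed field of a decomposition group at $v$. It has a place above $v$, again denoted $v$, with completion $F$. The extension $\bF'/\bF''$ is solvable. The restriction $r|_{\Gamma_{\bF'}}$ is irreducible, since the image of $r$ contains an open subgroup of $H^{\rm der}(\cO_E)$. By solvable descent \cite[Lemma 2.2.2]{blggt}, $r|_{\Gamma_{\bF''}}$ is automorphic. We replace $\bF$ by $\bF''$; its degree is still even.

After a twist by a power of $|\det|$ we have a cuspidal representation $\Pi$ of $\GL_N({\mathbb A}_\bF)$ whose parameter at almost every place $u$ is $\WD(r|_{\Gamma_{\bF_u}})^{\rm ss}|\cdot|^{m/2}$. It is self-dual, and its central character is trivial if $N$ is odd. By \cite{blggt2} the compatibility also holds at $v$, up to semisimplification. General position excludes monodromy, so the parameter of $\Pi_v$ is $\phi(\sigma_z)$.

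Through $\iota$, the real places of $\bF$ correspond to the embeddings $\bF\to\Qb$. Each of these induces an embedding $\tau$ of $F$. At the corresponding real place, the parameter of $\Pi$ is the sum of the representations induced from the characters $(s/\bar s)^{\kappa_{\tau,i}}$ of ${\mathbb C}^\times$, and of one character if $N$ is odd. If $N$ is even, then $\kappa_{\tau,i}\in\frac12+{\mathbb Z}$, so these summands are pairwise distinct, irreducible and symplectic. By \cite[Theorem 1.4.2]{art}, $\Pi$ is then of symplectic type. In both cases $\Pi$ is a simple generic parameter for the split group of the type of $G$.

{\it Step 4: Descent to a definite group.} Since $[\bF:{\mathbb Q}]$ is even, this split group has an inner form ${\bf G}$ over $\bF$ which is compact at all real places and split at all finite places. Arthur's multiplicity formula holds for ${\bf G}$ \cite[Theorem 4.0.1]{tai}. The component group of a simple parameter is trivial, so every member of the global packet of $\Pi$ is automorphic.

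At a real place the packet consists of the representation with highest weight $\lambda_\tau$. At $v$ the parameter factors through the dual of the Levi subgroup of $\sigma$, and the packet consists of the constituents of the representations induced from the packet of that Levi subgroup \cite[\S2.4]{art}. It therefore contains the irreducible representation $I(\sigma_z)$. We obtain an automorphic representation $\pi=\pi_\infty\otimes\pi^\infty$ of ${\bf G}({\mathbb A}_\bF)$ with $\pi_v=I(\sigma_z)$.

{\it Step 5: The norm.} Use $\iota$ to regard $\pi_\infty$ as an algebraic representation ${\mathcal V}$ of ${\bf G}(\bF\otimes\Qp)$. Its restriction to ${\bf G}(\bF_v)=G$ is a multiple of $V$. The representation $\pi^\infty$ embeds in the space of smooth functions $\Phi:{\bf G}({\mathbb A}_\bF^\infty)\to{\mathcal V}^\vee$ with $\Phi(\gamma g)=\gamma\Phi(g)$ for $\gamma\in{\bf G}(\bF)$. Writing $g_p$ for the component of $g$ above $p$, the assignment
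$$\Phi\otimes w\longmapsto\big[g\mapsto\langle\Phi(g),g_pw\rangle\big]$$
is a non-zero $G$-equivariant map from $\pi^\infty\otimes{\mathcal V}$ to the continuous functions on the compact set ${\bf G}(\bF)\backslash{\bf G}({\mathbb A}_\bF^\infty)$. As a representation of $G$, its source is a direct sum of copies of $I(\sigma_z)\otimes V$. On at least one copy the supremum norm pulls back to a non-zero invariant seminorm.\epf

\section{Integral structures in locally algebraic representations}

\begin{satz}\label{main} Let $p\ge p_0(n)$ and suppose that $\sigma$ has no monodromy.

(a) If $\nu(\sigma)\in\cC_V$, then $I(\sigma)\otimes V$ carries a non-zero $G$-invariant seminorm.

(b) If $I(\sigma)$ is irreducible, then $I(\sigma)\otimes V$ admits a $G$-invariant norm if and only if $\nu(\sigma)\in\cC_V$.
\end{satz}

\pf (a) Let $R=\Qb[z_1^{\pm1},\dots,z_k^{\pm1}]$. The universal unramified twist $\sigma\otimes R$ is a finitely generated representation of the Levi subgroup. Parabolic induction preserves finite generation \cite[Ch.~VI]{ren}. So $M=I(\sigma\otimes R)\otimes V$ is a finitely generated $R[G]$-module, and its specializations are the $I(\sigma_z)\otimes V$.

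By Proposition \ref{closed}, the set of $z\in(\overline{\mathbb Z}_p^\times)^k$ for which $I(\sigma_z)\otimes V$ carries a non-zero invariant seminorm is closed. For all such $z$, and indeed for all $z\in(\overline{\mathbb Z}_p^\times)^k$, we have $\nu(\sigma_z)=\nu(\sigma)$. By Proposition \ref{global}, the closed set contains every $z\in(\overline{\mathbb Z}_p^\times)^k$ for which $\sigma_z$ is in general position. These $z$ are dense, so the set contains $1$.

(b) The representation $I(\sigma)\otimes V$ is irreducible \cite[Appendix]{stp}. The kernel of an invariant seminorm is a subrepresentation, so a non-zero invariant seminorm is a norm. The converse is Lemma \ref{necessary}.\epf

For an unramified character $\chi$ of $T$ we identify ${\mathfrak H}$ with the spherical Hecke algebra by means of ${\rm ind}_K^GV\cong({\rm ind}_K^G1)\otimes V$. We use the character by which this algebra acts on $I(\chi)^K$ to define $M_\chi(V)$.

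\begin{satz}\label{spherical} Let $p\ge p_0(n)$. Then $M_\chi(V)$ carries a non-zero $G$-invariant seminorm if and only if $\nu(\chi)\in\cC_V$. In particular, the completion of ${\rm ind}_K^GV$ has a non-zero specialization at every point of the Banach--Hecke algebra.
\end{satz}

\pf The representation ${\rm ind}_K^GV$ is generated by $V$. Every invariant seminorm on it is therefore bounded by a multiple of the supremum norm. Hence $M_\chi(V)$ carries a non-zero invariant seminorm if and only if $\ker(\chi)\cdot{\rm ind}_K^GV$ is not dense, that is, if and only if the completed specialization is non-zero. In that case the character of ${\mathfrak H}$ is continuous for the operator norm. By \cite[\S2]{bs}, continuity is equivalent to $\nu(\chi)\in\cC_V$.

Conversely, let $\nu(\chi)\in\cC_V$. There are characters in general position arbitrarily close to $\chi$. Applying Proposition \ref{global} to them, we find unramified characters $\chi_j\to\chi$ such that $I(\chi_j)$ is irreducible and $I(\chi_j)\otimes V$ carries a non-zero invariant seminorm. As $I(\chi_j)$ is generated by its $K$-fixed vector, $I(\chi_j)\otimes V$ is a quotient of $M_{\chi_j}(V)$. By the Satake isomorphism, the corresponding characters of ${\mathfrak H}$ converge pointwise. Proposition \ref{closed}, with $R={\mathfrak H}$ and $M={\rm ind}_K^GV$, completes the proof.\epf

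{\it Remark:} This gives a substitute, valid in all weights, for the freeness theorem of \cite{gk}. Suppose that $V$ and $\chi$ are defined over a finite extension $E/\Qp$, that $\nu(\chi)\in\cC_V$, and that $M_\chi(V)$ is irreducible. Let $V^\circ$ be a $K$-stable $\cO_E$-lattice in the $E$-form of $V$. The image of ${\rm ind}_K^GV^\circ$ in $M_\chi(V)$ is bounded for an invariant norm. It thus meets every finite dimensional $E$-subspace in a finitely generated module, and being of countable rank it is $\cO_E$-free. So the specialization of the integral universal module at $\chi$ is free modulo its torsion.

\end{document}
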